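\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title{A Nullstellensatz for the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}

\begin{document}

\begin{abstract}
We prove that a scheme of finite type over the Fargues--Fontaine curve has a section as soon as it acquires one over a larger algebraically closed perfectoid field, and that classical points are dense in moduli of sections. Both results, together with a Greenberg approximation theorem for Banach--Colmez spaces, follow from the positivity of the tangent bundle along Zariski dense sections.
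\end{abstract}

\maketitle

\section{Introduction}

Fargues and Fontaine (\cite{FF}) attach a curve $X_F$ to a finite extension $E$ of $\mathbb{Q}_p$ and an algebraically closed perfectoid field $F$ of characteristic $p$. Many moduli spaces in $p$-adic Hodge theory are spaces $\cM_Z$ of sections of a scheme $Z\to X_F$. Vector bundles give Banach--Colmez spaces, and nonlinear examples include Rapoport--Zink spaces at infinite level (\cite{IW}) and the charts of Fargues and Scholze for the stack of $G$-bundles (\cite{FS}).

For a projective curve over an algebraically closed field, the space of sections is locally of finite type, so Hilbert's Nullstellensatz provides a rational point whenever it is nonempty. The curve $X_F$ is not a scheme over $F$, and $\cM_Z$ is only a diamond. Saying that it is nonempty means that $Z$ has a section over $X_{F'}$ for some extension $F'$ of $F$. One would like to come back to $F$ by a Nullstellensatz for perfectoid balls (\cite{Gl} question 1.5). Gleason proved such a statement in dimension one, and in general under strong hypotheses on the ground field, but he also showed that it is false over $\mathbb{C}_p$.

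This leaves the question of whether the Nullstellensatz holds for equations that are algebraic over the curve. We answer it for every $F$, with no restriction on the singularities.

\begin{theorem}\label{A}
Let $F\subset F'$ be algebraically closed perfectoid fields of characteristic $p$, and $Z$ be a scheme of finite type over $X_F$. If there is an $X_F$-morphism $X_{F'}\to Z$, then $Z\to X_F$ has a section.

Moreover, if $Z$ is affine over $X_F$, or smooth and quasi-projective over $X_F$, then the $F$-points are dense in the diamond $\cM_Z$.
\end{theorem}

\begin{corollary}\label{EC}
The function field $K_F$ of $X_F$ is existentially closed in $K_{F'}$, i.e.\ a variety over $K_F$ with a $K_{F'}$-point has a $K_F$-point.
\end{corollary}

Thus in looking for rational points over $K_F$, as in the $C_1$ conjecture of Fargues (\cite{Fa}), one may enlarge $F$ at will.

Behind theorem \ref{A} is an analogue of Greenberg's approximation theorem (\cite{Gr}). Write $P_{F,m}=H^0(X_F,\cO(m))$, which is a Banach space over $E$, and $P_F=\bigoplus_m P_{F,m}$.

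\begin{theorem}\label{B}
Let $f=(f_1,\dots,f_s)$ be homogeneous elements of $P_F[T_1,\dots,T_n]$, where $T_i$ has degree $m_i\geq 0$. For all $M,\varepsilon>0$ there is $\delta>0$ with the following property. If $F'$ is an algebraically closed perfectoid extension of $F$ and $v\in\bigoplus_i P_{F',m_i}$ satisfies $\|v\|\leq M$ and $\|f(v)\|\leq\delta$, then $f$ has a zero $v'\in\bigoplus_i P_{F',m_i}$ with $\|v-v'\|\leq\varepsilon$.
\end{theorem}

In particular, polynomial maps between these Banach spaces send closed balls to closed sets. For linear equations, theorems \ref{A} and \ref{B} belong to Colmez's theory (\cite{Co}, \cite{LB}). We reduce the general case to the linear one by the following desingularization theorem.

\begin{theorem}\label{C}
Let $Z$ be of finite type over $X_F$. Every $X_F$-morphism $z:X_{F'}\to Z$ factors as
\[
X_{F'}\overset{y}{\longrightarrow}Y\longrightarrow Z,
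\]
where $Y$ is smooth and quasi-projective over $X_F$ and all slopes of $y^*T_{Y/X_F}$ are positive. If $Z$ is smooth over $X_F$ and $z$ is dominant, then all slopes of $z^*T_{Z/X_F}$ are positive.
\end{theorem}

Without the positivity, this is in the spirit of N\'eron--Popescu desingularization (\cite{Po}). The positivity is exactly the hypothesis of the Jacobian criterion of Fargues and Scholze. A precedent is the theorem of Ivanov and Weinstein (\cite{IW}), who verify that hypothesis on basic EL Rapoport--Zink spaces away from the locus with extra endomorphisms.

To prove theorem \ref{C}, we repeatedly adjoin the Harder--Narasimhan filtration of the tangent bundle as a new unknown, until its positive part stabilizes and defines a foliation. The leaf through the section is algebraic. If it were not defined over $F$, it would have more small deformations than its nonpositive normal bundle allows.

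The slope argument for integrability goes back to Miyaoka (\cite{Mi}), and the algebraicity argument follows Bost (\cite{Bo}) and Bogomolov--McQuillan (\cite{BM}). Newton's method with syzygies is an elementary form of the implicit function theorem for exact sequences (\cite{Ha}). The use of ultraproducts for approximation theorems comes from \cite{BDLD}. Analysis over $\mathbb{Q}_p$ on the points of Banach--Colmez spaces is also used by Howe and Li (\cite{HL}).

\subsection*{Convention}

We fix a finite extension $E/\mathbb{Q}_p$ with uniformizer $\pi$ and residue field $\mathbb{F}_q$, and put $|\pi|=\rho:=1/q$. The letters $F,F',F_1,\dots$ denote complete algebraically closed nonarchimedean fields containing $\mathbb{F}_q$, and embeddings between them are isometric. We write $X,X',X_1,\dots$ for the corresponding curves and $K,K',K_1,\dots$ for their function fields. For an $X$-scheme $Z$, we put
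\[
Z(F'):=\Hom_X(X',Z).
\]
If $Z$ is of finite type and $z\in Z(F')$, then
\[
\cT_z:=\mathcal{H}om(z^*\Omega_{Z/X},\cO_{X'})
\]
is a vector bundle on $X'$, even when $Z$ is singular.

Banach spaces are over $E$ and have ultrametric norms, and direct sums carry the maximum norm. We use the open mapping theorem and the fact that closed subspaces have closed complements (\cite{Sch} sections 8 and 10). We write $\fc=2^{\aleph_0}$ for the cardinality of $E$.

\section{The Fargues--Fontaine curve}

We collect the properties of the curve that we need, and then study how it varies with $F$.

\subsection{Definitions and basic properties}

The ring $W_{\cO_E}(\cO_F)[\frac1\pi]$ carries the Gauss norm
\[
\Big\|\sum_n [a_n]\pi^n\Big\|=\max_n|a_n|\rho^n .
\]
It extends to a multiplicative norm on the ring $B_F$ of \cite{FF}. By definition,
\[
P_{F,m}=B_F^{\varphi=\pi^m},\qquad P_F=\bigoplus_{m\geq0}P_{F,m},\qquad X=X_F=\operatorname{Proj}P_F.
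\]

\begin{theorem}\label{known}
(\cite{FF} chapters 4, 6 and 8, \cite{FS} section II.2; for (5), \cite{Co} and \cite{LB})
\begin{enumerate}
\item Each $P_{F,m}$ is a Banach space, $P_{F,0}=E$, and
\[
L:\mathfrak{m}_F\longrightarrow P_{F,1},\qquad L(t)=\sum_{n\in\mathbb{Z}}[t^{q^n}]\pi^{-n}
\]
is a continuous bijection.
\item For $m\geq1$, a nonzero element of $P_{F,m}$ is a product of $m$ elements of $P_{F,1}$, which are unique up to order and up to $E^\times$.
\item $X$ is an integral regular Noetherian scheme of dimension one, its line bundles are the $\cO(m)$, and $H^0(X,\cO(m))=P_{F,m}$. A nonzero element of $P_{F,1}$ has exactly one zero, which is simple. This identifies $(P_{F,1}\setminus 0)/E^\times$ with the set of closed points.
\item Every vector bundle is a direct sum of the stable bundles $\cO(\lambda)$, $\lambda\in\mathbb{Q}$, and $\cO(\lambda)\otimes\cO(\mu)$ is a sum of copies of $\cO(\lambda+\mu)$. We have $H^0(\cO(\lambda))=0$ if and only if $\lambda<0$, and $H^1(\cO(\lambda))=0$ if and only if $\lambda\geq0$. The formation of $\cO(\lambda)$ commutes with extension of $F$.
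\item A morphism of vector bundles induces a map with closed image between the Banach spaces of global sections.
\end{enumerate}
\end{theorem}

We call a bundle positive, resp.\ nonnegative, if all its slopes are $>0$, resp.\ $\geq0$. The global sections of a nonnegative bundle span its generic fibre. Indeed, $\cO(d/h)$ is the pushforward of $\cO(d)$ from $X\otimes_EE_h$, where $E_h/E$ is unramified of degree $h$, and we can multiply one nonzero section by a basis of $E_h/E$. Note also that $X$ is excellent, being a Dedekind scheme of characteristic $0$.

\begin{lemma}\label{regular}
For $F\subset F'$, the morphism $X'\to X$ is affine and regular.
\end{lemma}

\begin{proof}
Two elements $\ell_1,\ell_2\in P_{F,1}$ that are independent over $E$ have no common zero on $X$ or on $X'$. Hence the morphism is defined, and it is affine over each $D_+(\ell_i)$. It is flat, being a dominant morphism of Dedekind schemes. By theorem \ref{known} (3), the fibre over a closed point is a reduced point, and the generic fibre is a localization of $X'$. These fibres are regular, hence geometrically regular as the residue fields have characteristic $0$.
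\end{proof}

\begin{definition}
A system over $F$ is a column $f=(f_j)$ of finitely many homogeneous elements of $P_F[T_1,\dots,T_n]$, where $\deg T_i=m_i\geq0$. It defines a closed subscheme $Z$ of the total space $\mathbb{V}$ of $\cV=\bigoplus_i\cO(m_i)$. A syzygy matrix for $f$ is a finite matrix $R$ of homogeneous polynomials with $Rf=0$, whose rows generate the sheaf of relations between the $f_j$ on $\mathbb{V}$.
\end{definition}

Let $\cV'$ and $\cV''$ be the sums of line bundles given by the degrees of the $f_j$ and of the rows of $R$. Let $V(F')$, $V'(F')$, $V''(F')$ be the global sections of $\cV,\cV',\cV''$ on $X'$. Then $f$ is a polynomial map $V(F')\to V'(F')$ with zero set $Z(F')$. At a zero $v$, the Jacobian matrix and $R$ give a complex
\begin{equation}\label{complex}
\cV\overset{df_v}{\longrightarrow}\cV'\overset{R(v)}{\longrightarrow}\cV''
\end{equation}
of bundles on $X'$, and $\ker(df_v)=\cT_v$.

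\begin{lemma}\label{presentation}
Every affine $X$-scheme $Z$ of finite type is defined by a system, and any finite set of sections of the bundles $\cO_Z(m)$, $m\geq0$, can be included among the variables. Every system has a syzygy matrix. Every $X$-morphism from $X'$ to an $X$-scheme of finite type factors through an affine $X$-scheme of finite type.
\end{lemma}

\begin{proof}
Here affine means affine over $X$. The algebra of $Z$, the ideal of $Z$ in $\mathbb{V}$, and the module of relations are each generated by a coherent $\cO_X$-submodule. As $\cO(1)$ is ample, a sufficiently positive twist of such a submodule is generated by finitely many global sections. This gives the first two statements. By lemma \ref{regular}, $X'$ is a cofiltered limit of affine $X$-schemes of finite type, which gives the last one.
\end{proof}

\subsection{Changing the perfectoid field}

The first lemma says that a point which is not defined over $F$ has many nearby conjugates.

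\begin{lemma}\label{embeddings}
Let $F\subset F''$, where $F''$ has cardinality $>\fc$, and let $t_1,\dots,t_l\in F''$ be elements not all in $F$. Let $F_1$ be the completed algebraic closure of $F(t_1,\dots,t_l)$ in $F''$. Given a finite set $S$ of homogeneous elements of $P_{F_1}$ and $\varepsilon>0$, consider the $F$-embeddings $\sigma:F_1\to F''$ such that
\[
\|\sigma(a)-a\|\leq\varepsilon\quad\text{for all }a\in S.
\]
Then $(\sigma t_1,\dots,\sigma t_l)$ takes more than $\fc$ values.
\end{lemma}

\begin{proof}
By theorem \ref{known} (1) and (2), it is enough to make $\sigma$ close to the inclusion on a given finite subset $S_0$ of $F_1$. Let $H_j$ be the completed algebraic closure of $F(t_1,\dots,t_j)$, and take the largest $j$ with $H_j\neq H_{j-1}$. Put $H=H_{j-1}$ and $t=t_j$, so that $t\notin H$ and $F_1=H_j$.

Let $\eta\in F''$ with $|\eta|$ smaller than the distance from $t$ to $H$. Then $|t+\eta-a|=|t-a|$ for all $a\in H$. Factoring polynomials, we see that $t\mapsto t+\eta$ defines an isometric $H$-embedding $\sigma_\eta$ of the completion $H'$ of $H(t)$ into $F''$. As $\eta\to0$, these isometries converge pointwise to the inclusion on $H(t)$, hence on $H'$.

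The separable closure of $H'$ is dense in $F_1$, so we can assume that $S_0\subset H'(\theta)$ with $\theta$ algebraic over $H'$. By continuity of roots, the image under $\sigma_\eta$ of the minimal polynomial of $\theta$ has a root $\theta_\eta$ with $\theta_\eta\to\theta$. Extend $\sigma_\eta$ by $\theta\mapsto\theta_\eta$, and then arbitrarily to the algebraic closure. The extension is isometric because $H'$ is complete, so it extends to $F_1$. All sufficiently small $\eta$ now work. There are more than $\fc$ of them, since $F''$ is a countable union of dilates of any ball around $0$.
\end{proof}

Next, let $(F_i)_{i\in I}$ be extensions of $F$ and $\mathcal{U}$ be an ultrafilter on $I$. Limits and the words ``almost all'' refer to $\mathcal{U}$. Let $F^*$ be the ring of bounded families $(a_i)$ modulo those with $\lim|a_i|=0$. With the absolute value $\lim|a_i|$, it is a complete algebraically closed extension of $F$.

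\begin{lemma}\label{ultra}
There are surjections $(v_i)\mapsto v^*$ from bounded families in $\prod_iP_{F_i,m}$ onto $P_{F^*,m}$, compatible with sums, products and the inclusion of $P_F$, such that $\|v^*\|=\lim\|v_i\|$. For $m=1$, the family $(L(t_i))$ is sent to $L(t^*)$, where $t^*$ is the class of $(t_i)$.
\end{lemma}

\begin{proof}
Functoriality of Witt vectors gives a ring homomorphism
\[
\Big(\prod_iW_{\cO_E}(\cO_{F_i})\Big)[\tfrac1\pi]=W_{\cO_E}\Big(\prod_i\cO_{F_i}\Big)[\tfrac1\pi]\longrightarrow W_{\cO_E}(\cO_{F^*})[\tfrac1\pi].
\]
It satisfies $\|v^*\|=\lim\|v_i\|$, because the tails of the Teichm\"uller expansions are uniformly small. Complete the source for the supremum of the Gauss norms and the target for the Gauss norm.

We have $\|L(t)\|=\max_n|t|^{q^n}\rho^{-n}$, so $(L(t_i))$ is bounded if and only if $\sup|t_i|<1$. In that case the series converge uniformly in $i$, so the family lies in the completed source and maps to $L(t^*)$. Every $t^*\in\mathfrak{m}_{F^*}$ occurs. This settles $m=1$. For $m>1$, use theorem \ref{known} (2): after rescaling the factors by powers of $\pi$, a bounded family of degree $m$ is a product of $m$ bounded families of degree one. For $m=0$, the map is the limit in the locally compact field $E$.
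\end{proof}

\section{Free sections}

In this section, we set up Newton's method near a section with nonnegative tangent bundle. The equations are in general overdetermined, so we keep track of their syzygies.

Let $V,V',V''$ be Banach spaces. Let $f:V\to V'$ and $R:V\to\Hom(V',V'')$ be continuous polynomial maps such that $R(v)f(v)=0$ for all $v$.

\begin{definition}
Let $C\geq1$. The pair $(f,R)$ is $C$-regular at $v\in V$ if for every $\omega\in V'$ there is $\xi\in V$ with
\[
\|\xi\|\leq C\|\omega\|,\qquad\|\omega-df_v(\xi)\|\leq\max\big(C\|R(v)\omega\|,\tfrac12\|\omega\|\big).
\]
\end{definition}

The condition only involves the operators $df_v$ and $R(v)$. By the ultrametric inequality, it is preserved when they are changed by operators of norm at most $1/(2C)$. It is also preserved when $C$ increases.

\begin{lemma}\label{newton}
Assume that $(f,R)$ is $C$-regular at $v_0$, and that for $v$ and $v+\xi$ in the unit ball around $v_0$ we have
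\[
\|f(v+\xi)-f(v)-df_v(\xi)\|\leq C\|\xi\|^2,
\]
\[
\max\big(\|df_v-df_{v_0}\|,\|R(v)-R(v_0)\|\big)\leq C\|v-v_0\|.
\]
If $\|f(v_0)\|\leq1/(2C^3)$, then $f$ has a zero $v$ with $\|v-v_0\|\leq C\|f(v_0)\|$.
\end{lemma}

\begin{proof}
The pair is $C$-regular throughout the ball of radius $1/(2C^2)$ around $v_0$. Given $v_k$ in this ball with $\|f(v_k)\|\leq\|f(v_0)\|$, apply the definition to $\omega=f(v_k)$ and put $v_{k+1}=v_k-\xi$. As $R(v_k)\omega=0$, we get
\[
\|f(v_{k+1})\|\leq\max\big(\tfrac12\|\omega\|,C^3\|\omega\|^2\big)\leq\tfrac12\|f(v_k)\|.
\]
Moreover $\|v_{k+1}-v_k\|\leq C\|f(v_k)\|\leq1/(2C^2)$. So the sequence stays in the ball and converges to the desired zero.
\end{proof}

For systems of fixed degrees with bounded coefficients, and for bounded $v_0$, the two displayed estimates hold with a constant that is independent of the perfectoid field. We use this without further comment.

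\begin{definition}
Let $Z$ be of finite type over $X$. A section $z\in Z(F')$ is free if it lands in the smooth locus of $Z\to X$ and $\cT_z$ is nonnegative.
\end{definition}

\begin{proposition}\label{free}
Let $Z$ be defined by a system $f$ with syzygy matrix $R$, and let $v\in Z(F')$ be free. Then
\[
V(F')\overset{df_v}{\longrightarrow}V'(F')\overset{R(v)}{\longrightarrow}V''(F')
\]
is exact and $R(v)$ has closed image. Consequently there is $C$ such that for every $\omega\in V'(F')$ there is $\xi\in V(F')$ with
\begin{equation}\label{strict}
\|\xi\|\leq C\|\omega\|,\qquad\|\omega-df_v(\xi)\|\leq C\|R(v)\omega\|.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal{I}$ be the ideal of $Z$. By the definition of $R$ and by smoothness, we have exact sequences
\[
\cV''^\vee\to\cV'^\vee\to v^*(\mathcal{I}/\mathcal{I}^2)\to0,\qquad 0\to v^*(\mathcal{I}/\mathcal{I}^2)\to\cV^\vee\to v^*\Omega_{Z/X}\to0,
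\]
the second being locally split. Dualizing shows that (\ref{complex}) is exact. It stays exact on global sections because $H^1(\cT_v)=0$, and the image of $R(v)$ is closed by theorem \ref{known} (5).

By the open mapping theorem, there is $\omega'$ with $R(v)\omega'=R(v)\omega$ and $\|\omega'\|\leq C_1\|R(v)\omega\|$. Applying it again, we have $\omega-\omega'=df_v(\xi)$ with $\|\xi\|\leq C_2\|\omega-\omega'\|$. This gives (\ref{strict}).
\end{proof}

\begin{corollary}\label{dense}
With assumptions as in proposition \ref{free}, suppose that $Z_{K'}$ is irreducible. Then every neighbourhood of $v$ in $Z(F')$ is Zariski dense in $Z_{K'}$.
\end{corollary}

\begin{proof}
Take a small ball around $v$ on which $(f,R)$ is $C$-regular. Let $\Sigma\subset Z_{K'}$ be the reduced Zariski closure of the set of zeros in this ball, and choose such a zero $v'$ that is a smooth point of $\Sigma$.

If $R(v')\omega=0$, regularity writes $\omega$ as $df_{v'}(\xi)$ plus an element of $\ker R(v')$ of norm at most $\frac12\|\omega\|$. Iterating gives $\omega\in df_{v'}(V(F'))$. In particular, $H^0(\cV)$ surjects onto the sections of the image sheaf $\im(df_{v'})$. As $H^1(\cV)=0$, we get $H^1(\cT_{v'})=0$. So $\cT_{v'}$ is nonnegative, and its global sections span the Zariski tangent space of $Z_{K'}$ at $v'$.

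For $\xi\in H^0(\cT_{v'})$, we have $\|f(v'+\pi^k\xi)\|=O(\rho^{2k})$. Lemma \ref{newton} then gives zeros of the form $v'+\pi^k\xi+O(\rho^{2k})$. Hence every homogeneous $G\in P_{F'}[T]$ vanishing on $\Sigma$ satisfies $dG_{v'}(\xi)=0$. Such polynomials generate the ideal of $\Sigma$, so $\xi$ is tangent to $\Sigma$. Thus $\dim\Sigma\geq\dim Z_{K'}$.
\end{proof}

\section{Positive foliations}

We now fix $F\subset F'$, and construct an algebraic leaf tangent to the positive part of the tangent bundle.

\begin{definition}
A model is an integral projective $X$-scheme $Y$ together with a dominant $y\in Y(F')$. Morphisms of models are $X$-morphisms respecting the sections. We denote by $\cT_y^+\subset\cT_y$ the step of the Harder--Narasimhan filtration consisting of the positive slopes.

A morphism $(Y',y')\to(Y,y)$ is rigid if $H^0(\cT_{y'})\to H^0(\cT_y)$ is injective. A model is stable if every rigid morphism to it induces an isomorphism $\cT^+_{y'}\cong\cT_y^+$.
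\end{definition}

\begin{lemma}\label{stable}
Every model receives a morphism from a stable model.
\end{lemma}

\begin{proof}
Let $u:\mathcal{A}\to\mathcal{B}$ be a map of positive bundles that is injective on $H^0$. Then $\ker u$ has no sections, so it has negative degree unless it is zero. The cokernel is a quotient of a positive bundle, so it has positive degree unless it is zero. Hence $\deg\mathcal{A}\leq\deg\mathcal{B}$, with equality only if $u$ is an isomorphism.

Rigid morphisms are closed under composition. So among the models with a rigid morphism to the given one, any model minimizing the nonnegative integer $\deg\cT_y^+$ is stable.
\end{proof}

\begin{theorem}\label{leaf}
Let $(Y,y)$ be a stable model. There is an integral closed subscheme $\Lambda\subset Y_{K'}$ with the following property. If $W$ is the normalization of its closure in $Y\times_XX'$, then $y$ lifts to a section $w$ of the smooth locus of $W\to X'$, and $\cT_w\to\cT_y$ is an isomorphism onto $\cT_y^+$.
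\end{theorem}

\begin{proof}
Write $\cT^+=\cT_y^+$, and let $r$ be its rank.

\emph{Step 1: a tower of models.} The surjection $y^*\Omega_{Y/X}\to(\cT^+)^\vee$ lifts $y$ to a section $y_1$ of the Grassmannian of locally free rank $r$ quotients of $\Omega_{Y/X}$. Let $Y_1$ be the reduced closure of its image. Then $(Y_1,y_1)$ is a model.

Let $\mathcal{N}$ be the kernel of this surjection. Modulo torsion, it is $(\cT_y/\cT^+)^\vee$. The kernel of $\cT_{y_1}\to\cT_y$ embeds into the relative tangent sheaf $\mathcal{H}om(\mathcal{N},(\cT^+)^\vee)$ of the Grassmannian, whose space of global sections is
\[
\Hom(\cT^+,\cT_y/\cT^+)=0.
\]
So $Y_1\to Y$ is rigid. Iterating, we get a tower $Y=Y_0\leftarrow Y_1\leftarrow Y_2\leftarrow\cdots$, and stability identifies each $\cT^+_{y_i}$ with $\cT^+$.

For a point $x\in X'$, put
\[
A_x:=\bigcup_i\cO_{Y_i,y_i(x)}\subset\cO_{X',x}.
\]
This is a local inclusion of local rings. The fraction field $K_\infty$ of $A_x$ is independent of $x$. Let $M_i=\Omega_{Y_i/X}\otimes A_x$. The tautological quotient on $Y_{i+1}$ gives a surjection $M_i\to Q_i$ onto a free $A_x$-module of rank $r$, whose base change to $\cO_{X',x}$ is $(y_i^*\Omega_{Y_i/X})_x\to(\cT^+_x)^\vee$.

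As $Q_{i+1}$ embeds into $(\cT_x^+)^\vee$, the map $M_i\to M_{i+1}$ induces $Q_i\to Q_{i+1}$. This is an isomorphism, since it becomes one after a local base change. Passing to the colimit, we obtain a surjection $\Omega_{A_x/X}\to Q_x$ onto a free module of rank $r$. Its dual $\cD_x$ is a module of $\cO_X$-linear derivations of $A_x$, and
\[
\cD_x\otimes_{A_x}\cO_{X',x}=\cT_x^+.
\]
These constructions are compatible with localization at the generic point.

\emph{Step 2: integrability.} For $\partial,\partial'\in\cD_x$, the restriction of $[\partial,\partial']$ to $\cO_{Y_i,y_i(x)}$ is an element of $\cT_{y_i,x}$. Its class modulo $\cT^+_x$ is alternating and $A_x$-bilinear in $(\partial,\partial')$. As $x$ varies, we obtain a morphism of vector bundles
\[
\textstyle\bigwedge^2\cT^+\longrightarrow\cT_{y_i}/\cT^+.
\]
It vanishes, because the source is positive and the target has slopes $\leq0$. Hence $[\partial,\partial']$ kills $\ker(M_i\to Q_i)$ for every $i$, which means that $[\partial,\partial']\in\cD_x$.

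\emph{Step 3: the formal leaf.} Choose $u_1,\dots,u_r\in\cO_{Y,y(x)}$ whose differentials form a basis of $Q_x$, and let $\partial_1,\dots,\partial_r$ be the dual basis of $\cD_x$. Their brackets lie in $\cD_x$ and kill every $u_j$, so the $\partial_j$ commute. Taylor's formula defines a homomorphism of $\cO_X$-algebras
\[
e:A_x\longrightarrow\cO_{X',x}[[s_1,\dots,s_r]],\qquad e(a)=\sum_\alpha\partial^\alpha(a)\frac{s^\alpha}{\alpha!}.
\]
It extends to $K_\infty\to K'[[s]]$, and it gives an $X'$-morphism
\[
\epsilon_x:\operatorname{Spec}\cO_{X',x}[[s]]\longrightarrow Y\times_XX'
\]
which restricts to $y$ on $s=0$.

Over $K'$, this is independent of the choices up to a change of variables. Indeed, let $e',u'_k,\partial'_k,s'_k$ come from another choice of the point and the functions. Define an isomorphism $\psi:K'[[s']]\to K'[[s]]$ by $s'_k\mapsto e(u'_k)-u'_k$. If $\partial'_k=\sum_ja_j\partial_j$, then $D_k=\sum_je(a_j)\,\partial/\partial s_j$ satisfies $e\partial'_k=D_ke$, hence $D_k\psi(s'_l)=\delta_{kl}$. So $\psi^{-1}e$ intertwines $\partial'_k$ with $\partial/\partial s'_k$, which forces $e=\psi e'$. Moreover $\psi$ respects the identifications of $(s)/(s)^2$ and $(s')/(s')^2$ with $(\cT^+)^\vee_{K'}$ given by $s_j\mapsto du_j$ and $s'_k\mapsto du'_k$.

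Let $\Lambda\subset Y_{K'}$ be the scheme-theoretic image of $\operatorname{Spec}K'[[s]]$. It is integral.

\emph{Step 4: $\dim\Lambda\leq r$.} This is clear for $r=0$. Otherwise let $\mu>0$ be the smallest slope of $\cT^+$. Embed $Y$ in $\mathbb{P}^n_X$ and write $y=(z_0:\dots:z_n)$, where the $z_i\in P_{F',m}$ have no common zero.

Let $G\in K'[T_0,\dots,T_n]$ be a form of degree $N$. Given $x$, choose $i$ with $z_i(x)\neq0$, and let $\nu(G)$ be the order in $s$ of the pullback of $G/T_i^N$ to $K'[[s]]$. Thus $\nu(G)=\infty$ exactly when $G$ vanishes on $\Lambda$. If $\nu(G)\geq j$, the term of degree $j$, multiplied by $z_i^N$, is a rational section of $\Sym^j(\cT^+)^\vee\otimes\cO(Nm)$. By step 3, both $\nu(G)$ and this section are independent of all choices. The section is regular at $x$ whenever the coefficients of $G$ are.

Let $\cE$ be the trivial bundle on $X'$ of forms of degree $N$, and $\cE^j$ the subbundle defined by $\nu\geq j$. We have just constructed injections
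\[
\cE^j/\cE^{j+1}\hookrightarrow\Sym^j(\cT^+)^\vee\otimes\cO(Nm).
\]
If $r_j$ is the rank of the left hand side, then $r_j\leq\binom{j+r-1}{r-1}$, and its degree is at most $r_j(Nm-j\mu)$. The rank $h(N)=\sum_jr_j$ of $\cE/\cE^\infty$ is the Hilbert function of $\Lambda$. A quotient of a trivial bundle has nonnegative degree, so
\[
\sum_jjr_j\leq\frac{Nm}{\mu}\,h(N).
\]
Therefore the indices $j\leq2Nm/\mu$ account for at least half of $h(N)$. This gives $h(N)=O(N^r)$, as desired.

\emph{Step 5: smoothness.} For a closed point $x$, the morphism $\epsilon_x$ has normal source and dominates the closure of $\Lambda$, so it lifts uniquely to $W$. Setting $s=0$ gives an $\cO_{X',x}$-point of $W$. By step 3, these points have the same generic value, so they define a section $w$. We get local homomorphisms of $\widehat{\cO}_{X',x}$-algebras
\[
\widehat{\cO}_{W,w(x)}\longrightarrow\widehat{\cO}_{X',x}[[s_1,\dots,s_r]].
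\]
They are surjective, as $s_j=e(u_j)-u_j$ is in the image. The source is a domain because $W$ is normal and excellent, and it has dimension at most $r+1$ by step 4. Hence these maps are isomorphisms. So $W\to X'$ is smooth along $w$, and $\cT_{w,x}$ has the basis $\partial/\partial s_j$, which maps to the basis $\partial_j$ of $\cT^+_x$.
\end{proof}

\section{Desingularization and the Nullstellensatz}

In this section, we show that the leaf is the whole of $Y$, and deduce the results of the introduction.

\begin{theorem}\label{main}
Let $(Y,y)$ be a stable model and $Y^\nu$ be the normalization of $Y$. Then $y$ lifts to a section of the smooth locus of $Y^\nu\to X$ whose tangent bundle is positive.
\end{theorem}

\begin{proof}
Let $\Lambda,W,w$ be as in theorem \ref{leaf}. Embed $Y$ in $\mathbb{P}^n_X$, and represent $y$ by $z=(z_0,\dots,z_n)\in P_{F',m}^{n+1}$ without common zero.

Choose $N$ such that $\Lambda$ is cut out as a scheme by the space $I_N$ of forms of degree $N$ vanishing on it. Let $g_1,g_2,\ldots\in K'$ be the finitely many nonzero coefficients of the reduced echelon basis of $I_N$. By theorem \ref{known}, each $g_i$ is an element of $E^\times$ times a quotient of two products of elements $L(t)$, with no factor of the numerator $E$-proportional to a factor of the denominator. Let $t_1,\dots,t_l\in F'$ be all the elements $t$ that occur.

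We claim that they lie in $F$. Granting this, $\Lambda$ is defined over $K$. It contains $y$, which is dominant, so $\Lambda=Y_{K'}$. Normalization commutes with regular base change, so $W=Y^\nu\times_XX'$ by lemma \ref{regular}. The theorem then follows from theorem \ref{leaf}.

Suppose that the claim fails. Choose $F''\supset F'$ of cardinality $>\fc$, and let $F_1\subset F'$ be the completed algebraic closure of $F(t_1,\dots,t_l)$. For an $F$-embedding $\sigma:F_1\to F''$, let $\sigma I_N$ be the space of forms over $K''$ spanned by the conjugate of the echelon basis. This space determines the $\sigma g_i$. Their divisors determine the $L(\sigma t_j)$ up to order and up to $E^\times$, so they leave at most $\fc$ possibilities for $(\sigma t_1,\dots,\sigma t_l)$. We will prove:
\begin{itemize}
\item[$(*)$] For $\sigma$ sufficiently close to the inclusion on a suitable finite set of homogeneous elements of $P_{F_1}$, the space $\sigma I_N$ takes at most $\fc$ values.
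\end{itemize}
This contradicts lemma \ref{embeddings}.

\emph{Step 1: passing to cones.} Let $\widetilde Y$ be the closure of the affine cone over $Y_K$ in the total space of $\cO(m)^{n+1}$ on $X$. Let $f$ be a system over $F$ defining it in this total space, so that $f(z)=0$.

The variety $\Lambda$ descends to $\Lambda_1\subset Y_{K_1}$. Let $\widetilde W$ be the normalization of the closure of the cone over $\Lambda_1$. It is an affine $X_1$-scheme of finite type with a map to $\widetilde Y$. By lemma \ref{regular}, its formation commutes with base change to $X'$. Hence $\widetilde W_{K'}$ is irreducible, and away from the vertex $\widetilde W\times_{X_1}X'$ is a $\mathbb{G}_m$-torsor over $W$.

The pair $(w,z)$ therefore defines $\tilde w\in\widetilde W(F')$, landing in the smooth locus, and we have exact sequences
\[
0\to\cO\to\cT_{\tilde w}\to\cT_y^+\to0,\qquad0\to\cO\to\cT_z\to\cT_y\to0.
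\]
So $\tilde w$ is free, and $\cT_{\tilde w}\to\cT_z$ is injective with cokernel $\cT_y/\cT_y^+$. The latter has slopes $\leq0$, so its global sections form a finite dimensional $E$-vector space. All this remains true on $X''$.

By lemma \ref{presentation}, we can define $\widetilde W$ by a system $h$ over $F_1$ whose first $n+1$ variables are those of $\widetilde Y$. Let $R$ be a syzygy matrix for $h$, and $\tau$ the projection to the first $n+1$ variables. For every $\sigma$, the map $\tau$ sends the zeros of $\sigma h$ over $F''$ to common zeros of $f$ and $\sigma I_N$.

\emph{Step 2: small slices.} Put $V=P_{F'',m}^{n+1}$, and consider the subspaces
\[
H_1:=\tau\big(H^0(X'',\cT_{\tilde w})\big)\ \subset\ H:=H^0(X'',\cT_z)=\ker(df_z)\ \subset\ V.
\]
They are closed by theorem \ref{known} (5), and $H/H_1$ is finite dimensional. Choose a continuous projection $p_1:V\to H_1$. Then $H_0:=H\cap\ker p_1$ is finite dimensional, and we choose a continuous projection $p_0:V\to H_0$.

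The map $(p_1,p_0)$ is an isomorphism $H\to H_1\oplus H_0$, and $df_z$ has kernel $H$ and closed image. By the open mapping theorem, there is $C_1$ with
\[
\|\xi\|\leq C_1\max\big(\|df_z(\xi)\|,\|p_1\xi\|,\|p_0\xi\|\big)\quad\text{for all }\xi\in V.
\]
If $v,v'$ are zeros of $f$ within distance $b\leq1$ of $z$, then $\|df_z(v-v')\|\leq C_2b\|v-v'\|$. So $(p_1,p_0)$ is injective on the zeros of $f$ in a small ball $\mathfrak{B}$ around $z$. It follows that, for each $u\in H_1$, the slice
\[
S_u:=\{v\in\mathfrak{B}\ |\ f(v)=0,\ p_1v=u\}
\]
injects into $H_0$, and has at most $\fc$ elements.

\emph{Step 3: conjugate leaves meet the slices.} For $\sigma$ as above and $u\in H_1$, consider the polynomial maps of Banach spaces over $E$, formed with sections on $X''$,
\[
\Phi_{\sigma,u}(a)=\big((\sigma h)(a),\ p_1\tau(a)-u\big),\qquad R_\sigma(a)(\omega,\omega')=(\sigma R)(a)\,\omega .
\]
They satisfy $R_\sigma(a)\Phi_{\sigma,u}(a)=0$.

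Take $\sigma$ to be the inclusion and $a=\tilde w$. Then $\im d\Phi_{\sigma,u}=\ker R_\sigma$, by proposition \ref{free} and because $p_1\tau$ maps $\ker(dh_{\tilde w})$ onto $H_1$. Also $R_\sigma$ has closed image. As in proposition \ref{free}, the pair is $C$-regular at $\tilde w$ for some $C$. Hence it is $C$-regular at every $a$ in a small ball $\mathfrak{B}'$ around $\tilde w$, for every $u$ and for every $\sigma$ close to the inclusion on the coefficients of $h$ and $R$. We can assume $\tau(\mathfrak{B}')\subset\mathfrak{B}$.

Let $k$ be the codimension of $I_N$ in the space of forms of degree $N$. By corollary \ref{dense}, applied over the ground field $F_1$, there are $a_1,\dots,a_k\in\widetilde W(F')\cap\mathfrak{B}'$ such that the points $\tau(a_j)$ impose independent conditions on forms of degree $N$. Put $u_j=p_1\tau(a_j)$.

As $\sigma$ approaches the inclusion on the coefficients of $h$ and $R$, we have $\Phi_{\sigma,u_j}(a_j)\to0$. Lemma \ref{newton} gives zeros $a_j^\sigma$ of $\Phi_{\sigma,u_j}$ with $a_j^\sigma\to a_j$. Independence of conditions is the nonvanishing of a minor, which is an open condition. So for $\sigma$ close enough to the inclusion, the points
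\[
\tau(a_j^\sigma)\in S_{u_j},\qquad j=1,\dots,k,
\]
impose $k$ independent conditions. The space $\sigma I_N$ has codimension $k$ and vanishes at these points, so it is the space of all forms of degree $N$ vanishing there. It is thus determined by an element of $S_{u_1}\times\dots\times S_{u_k}$, which proves $(*)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{C}]
By lemma \ref{presentation}, for the first statement we can assume that $Z$ is closed in the total space $\mathbb{V}$ of a vector bundle. The reduced closure of the image of $z$ in the projective completion of $\mathbb{V}$ is a model. Apply lemma \ref{stable} and theorem \ref{main}, and let $Y$ be the part of the resulting smooth locus that lies over $\mathbb{V}$.

In this construction $Y$ is integral and $y$ is dominant. If $Z$ is smooth and $z$ is dominant, then $\cT_y\to\cT_z$ is generically surjective, because the function fields have characteristic $0$. A positive bundle has no nonzero map to a bundle with slopes $\leq0$, so $\cT_z$ is positive.
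\end{proof}

To apply Newton's method we need an affine version.

\begin{corollary}\label{affine}
Let $Z$ be of finite type over $X$. Every $z\in Z(F')$ is the image of a free section of an affine $X$-scheme $Z_1$ of finite type under an $X$-morphism $Z_1\to Z$.
\end{corollary}

\begin{proof}
Take $Y$ and $y$ as in theorem \ref{C}, with $Y$ locally closed in $\mathbb{P}^n_X$, and represent $y$ by $v\in P_{F',m}^{n+1}$ without common zero. The punctured cone $U$ over $Y$ is locally closed in the total space of $\cO(m)^{n+1}$. The section $v\in U(F')$ is free, as $\cT_v$ is an extension of $\cT_y$ by $\cO$.

Let $G_1,\dots,G_k$ be homogeneous polynomials of degrees $e_i$ cutting out the complement of $U$ in its closure $\overline U$. The $G_i(v)$ define a surjection $\bigoplus_i\cO(-e_i)\to\cO$ on $X'$. Let $\mathcal{K}$ be its kernel, and choose $N\geq\max e_i$ such that $\mathcal{K}(N)$ is nonnegative. Take $\ell_1,\ell_2\in P_{F,1}$ without common zero. With new variables $T'_i,T''_i$ of degree $N-e_i$, define $Z_1$ over $\overline U$ by
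\[
\sum_iT'_iG_i=\ell_1^N,\qquad\sum_iT''_iG_i=\ell_2^N.
\]
Then $Z_1$ is affine over $X$, and it is a torsor under a vector bundle over $U$. As $H^1(\mathcal{K}(N))=0$, the section $v$ lifts to $Z_1$. The tangent bundle of the lift is an extension of $\cT_v$ by $\mathcal{K}(N)^2$, so the lift is free.
\end{proof}

\begin{proof}[Proof of theorem \ref{B}]
Let $Z$ be defined by $f$. If the statement fails, there are extensions $F_i$ of $F$ and $v_i\in V(F_i)$, for $i\in\mathbb{N}$, such that $\|v_i\|\leq M$, $\|f(v_i)\|\to0$, and no point of $Z(F_i)$ lies within $\varepsilon$ of $v_i$. Choose a nonprincipal ultrafilter. By lemma \ref{ultra}, we have $v^*\in Z(F^*)$.

Corollary \ref{affine} lifts $v^*$ to a free section $a^*\in Z_1(F^*)$. Define $Z_1$ by a system $h$ over $F$ whose first variables are those of $f$, and let $R$ be a syzygy matrix. We can represent $a^*$ by a bounded family $a_i$ whose first coordinates are $v_i$. Then $\lim\|h(a_i)\|=0$.

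Let $C\geq1$ be a constant for which (\ref{strict}) holds at $a^*$. We claim that $(h,R)$ is $2C$-regular at $a_i$, over $F_i$, for almost all $i$. If not, choose for almost all $i$ a vector $\omega_i$ violating the definition, scaled so that $\rho<\|\omega_i\|\leq1$. Apply (\ref{strict}) to $\omega^*\neq0$, and represent the resulting vector by a bounded family $\xi_i$. For almost all $i$, we then have $\|\xi_i\|\leq2C\|\omega_i\|$ and
\[
\|\omega_i-dh_{a_i}(\xi_i)\|\leq
\begin{cases}
2C\|R(a_i)\omega_i\|&\text{if }R(a^*)\omega^*\neq0,\\
\frac12\|\omega_i\|&\text{if }R(a^*)\omega^*=0.
\end{cases}
\]
This contradicts the choice of $\omega_i$, proving the claim.

For almost all $i$, lemma \ref{newton} now gives a point of $Z_1(F_i)$ within $\varepsilon$ of $a_i$. Its image in $Z(F_i)$ is within $\varepsilon$ of $v_i$, a contradiction.
\end{proof}

\begin{corollary}
For any system $f$ over $F$, the map $f:V(F)\to V'(F)$ sends closed balls to closed sets.
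\end{corollary}

\begin{proof}
If $c$ lies in the closure of the image of a ball, apply theorem \ref{B} to $f-c$, with $\varepsilon$ the radius of the ball.
\end{proof}

It remains to produce approximate solutions over $F$ from exact solutions over $F'$. By Robinson's model completeness theorem for algebraically closed valued fields (\cite{Ro}), $F$ is existentially closed in $F'$ as a valued field. Equivalently, $F'$ embeds over $F$, as a valued field, in an ultrapower $F^I/\mathcal{U}$. Write $(a_i)$ for a representative of $a\in F'$. Then
\begin{equation}\label{los}
|a|\leq|b|\iff|a_i|\leq|b_i|\text{ for almost all }i.
\end{equation}
Comparing with elements of $F$, whose value group is dense, gives $\lim|a_i|=|a|$. So we obtain an isometric $F$-embedding $\iota:F'\to F^*$, where $F^*$ is formed with $F_i=F$ for all $i$.

\begin{lemma}\label{limit}
Let $Z$ be defined by a system over $F$, and $z\in Z(F')$. Then $\iota(z)=v^*$ for a bounded family $v_i\in Z(F)$.
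\end{lemma}

\begin{proof}
Represent $\iota(z)$ by a bounded family $z_i\in V(F)$. Then $\lim\|f(z_i)\|=0$. By theorem \ref{B}, $Z(F)$ is nonempty and the distance $d_i$ from $z_i$ to $Z(F)$ has limit $0$. As $Z(F)$ is closed, we can choose $v_i\in Z(F)$ with $\|v_i-z_i\|\leq2d_i$.
\end{proof}

For $Z$ defined by a system $f$, the diamond $\cM_Z$ is the closed subdiamond $f=0$ of the Banach--Colmez space of $\cV$. For $Z$ smooth and quasi-projective, it is the locally spatial diamond of \cite{FS} section IV.4. In both cases it parametrizes sections over relative curves, and its $\operatorname{Spa}(F',\cO_{F'})$-points are $Z(F')$.

\begin{proof}[Proof of theorem \ref{A}]
The first statement follows from lemmas \ref{presentation} and \ref{limit}.

For the second, let $U\subset|\cM_Z|$ be open and nonempty. It contains a rank one point, given by some $z\in Z(F')$. By lemma \ref{presentation}, $z$ lifts to a zero of a system whose scheme maps to $Z$. Replace each variable of degree $0$ by its value in $E$, and each variable of degree $m\geq1$ by a product of $m$ new variables of degree one. By theorem \ref{known} (2), $z$ still lifts. Pulling back $U$, we can therefore assume that $Z$ is defined by a system in $n$ variables of degree one.

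By \cite{FS} proposition II.2.2, $L$ identifies $\cM_Z$ with a closed subspace of the perfectoid open unit polydisc. Write $z=L(t)$ with $t\in\mathfrak{m}_{F'}^n$. Then $U$ contains the trace of a rational neighbourhood of $t$, defined by finitely many inequalities
\[
|T_k|\leq|c'|,\qquad|\alpha_j(T)|\leq|\beta(T)|,\qquad|c|\leq|\beta(T)|,
\]
where $\alpha_j,\beta\in F[T_1^{1/p^\infty},\dots,T_n^{1/p^\infty}]$, $c,c'\in F^\times$ and $|c'|<1$. By (\ref{los}), almost all the representatives $t_i\in F^n$ of $t$ satisfy these inequalities.

Write the points of lemma \ref{limit} as $v_i=L(t'_i)$. Lemma \ref{ultra} and the injectivity of $L$ give $\lim|t'_i-t_i|=0$. The functions $\alpha_j$ and $\beta$ are uniformly continuous on the unit polydisc, and $c,c'\neq0$, so almost all $t'_i$ satisfy the inequalities as well. The corresponding $v_i$ are $F$-points of $U$.
\end{proof}

\begin{proof}[Proof of corollary \ref{EC}]
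We can assume that the variety is closed in $\mathbb{A}^n_K$. Write the coordinates of the $K'$-point as $z_j/z_0$, with $z_0,\dots,z_n\in P_{F',m}$ and $z_0\neq0$. Homogenizing the equations and clearing denominators gives a system over $F$ with the zero $z$. In lemma \ref{limit}, the norm of the zeroth coordinate of $v_i$ has limit $\|z_0\|\neq0$. So for almost all $i$ we can divide by this coordinate, and obtain a $K$-point.
\end{proof}

\begin{remark}
For $Y$ smooth and quasi-projective over $X$, the Jacobian criterion (\cite{FS} theorem IV.4.2) says that the open locus of $\cM_Y$ where the tangent bundle is positive is cohomologically smooth over $F$. By theorem \ref{C}, every rank one point of $\cM_Z$ therefore lies in the image of a diamond that is cohomologically smooth over $F$, however singular the equations of $Z$ may be.
\end{remark}

\begin{remark}
We have used that $E$ has characteristic $0$ in an essential way, notably in the Taylor expansion defining the formal leaf. We make no claim for $E=\mathbb{F}_q((\pi))$.
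\end{remark}

\end{document}
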